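\documentclass[a4paper,UKenglish]{lipics-v2019}
\usepackage{amsmath,amssymb}
\hideLIPIcs
\nolinenumbers

\title{Deciding Which Regular Transformations Have an SD-Regular Transducer Expression}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Deciding Which Regular Transformations Have an SDRTE}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Transducers}
\keywords{two-way transducers, first-order definability, transducer expressions, pumping}

\newcommand{\A}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\SDRTE}{\textsf{SDRTE}}
\newcommand{\PSPACE}{\textsf{PSPACE}}
\newcommand{\lend}{{\vdash}}
\newcommand{\rend}{{\dashv}}

\begin{document}
\maketitle

\begin{abstract}
Dartois, Gastin and Krishna proved that SD-regular transducer expressions (\SDRTE{}s) describe the same functions as aperiodic two-way transducers, namely the first-order definable ones. We extend their theorem to arbitrary deterministic two-way transducers, replacing aperiodicity of the machine by a necessary and sufficient condition on the function. A regular function $f$ has an \SDRTE{} if and only if, for all words $u,v,w$, the value $f(uv^nw)$ is eventually undefined or eventually of the form $x_0y_1^{n-n_0}x_1\cdots y_m^{n-n_0}x_m$. We show that testing this condition is \PSPACE-complete. This settles the open problem of deciding whether a regular function is first-order definable. We also prove that the $k$-chained Kleene stars of \SDRTE{}s form a strict hierarchy, as conjectured by the same authors.
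\end{abstract}

\section{Introduction}

The first-order (FO) definable languages are those given by star-free expressions, by counter-free automata, or by regular expressions whose stars are applied to prefix codes of bounded synchronisation delay \cite{Sch65,MP71,Sch75}. They are also the regular languages for which membership of $uv^nw$ is eventually independent of $n$. This last description refers only to the language, and it is the one that makes the class decidable.

Much of this theory has been carried over to functions on words. The \emph{regular functions} are those computed by deterministic two-way transducers (2DFTs), by monadic second-order (MSO) transductions \cite{EH01}, or by regular transducer expressions \cite{AFR14,DGK18}. Carton and Dartois \cite{CD15} showed that aperiodic 2DFTs correspond to FO transductions. Dartois, Gastin and Krishna \cite{DGK21} showed that they also correspond to SD-regular transducer expressions (\SDRTE{}s).

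These results start from a machine that is already aperiodic. They do not tell us whether the function computed by an arbitrary 2DFT has an \SDRTE{}, and no minimal 2DFT is available on which aperiodicity could be tested. The decidability of this question is recorded as a long-standing open problem in the conclusion of \cite{DGK21}.

\medskip\noindent\textbf{Our Contributions.}
We characterise the regular functions that have an \SDRTE{}, determine the complexity of recognising them, and show that the chained stars in these expressions cannot be restricted to a bounded width.

\medskip\noindent\textbf{A condition on the function.}
Call a partial function $f\colon\Sigma^*\to\Gamma^*$ \emph{steady} if, for all $u,v,w\in\Sigma^*$, either $f(uv^nw)$ is undefined for all large $n$, or there are integers $n_0,m\geq0$ and words $x_i,y_i$ such that
\[
 f(uv^{n_0+n}w)=x_0\,y_1^n\,x_1\cdots y_m^n\,x_m\qquad\text{for all }n\geq0.
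\]

\begin{theorem}\label{thm:main}
For a function $f$ computed by an arbitrary 2DFT, the following are equivalent: (1) $f$ is defined by an \SDRTE{}; (2) $f$ is an FO transduction; (3) $f$ is steady.
\end{theorem}

As an example, consider a 2DFT that scans $a^n$ twice, copying the odd positions in the first pass and the even positions in the second. It is not aperiodic, but it computes the identity, which is steady. If it also writes $b$ between the passes, it computes $a^{\lceil n/2\rceil}ba^{\lfloor n/2\rfloor}$, which is not steady. The second function has output length $n+1$, and under it every aperiodic language has an aperiodic preimage. So conditions on lengths and preimages alone would not give Theorem~\ref{thm:main}.

The difficult implication is (3)$\Rightarrow$(2). We first write $f(uv)$ as an alternating product of \emph{steady} functions of $u$ and of $v$. For each cut of the input, this singles out the part of the output that is due to the prefix. We then show that the parts obtained at consecutive cuts almost coincide, once periodic stretches of the output have been rearranged. Their differences provide the origins of an FO transduction.

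\medskip\noindent\textbf{The decision problem.}
We reduce steadiness to a test that compares a few letters of two outputs. This gives the optimal complexity, which is the same as for languages.

\begin{theorem}\label{thm:pspace}
It is \PSPACE-complete to decide whether a given 2DFT is equivalent to an \SDRTE{}, or equivalently to an aperiodic 2DFT. When an equivalent \SDRTE{} exists, one can be computed.
\end{theorem}

\medskip\noindent\textbf{The chained stars.}
The \emph{width} of an \SDRTE{} is the largest $k$ for which it uses a $k$-chained star or its reverse. Width $2$ suffices for unrestricted regular transducer expressions \cite{DGK18}. It is conjectured in \cite[Section~4.7]{DGK21} that this fails for \SDRTE{}s. We prove it at every level, for the functions proposed there.

\begin{theorem}\label{thm:width}
For every $k\geq1$, some \SDRTE{} of width $k+1$ is equivalent to no \SDRTE{} of width at most $k$.
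\end{theorem}

\medskip\noindent\textbf{Related Work.}
The closest decidability results are the following. Filiot, Gauwin and Lhote \cite{FGL19} decide FO definability of rational (one-way) functions using canonical bimachines, and show that the problem is \PSPACE-complete for bimachines. Boja\'nczyk \cite{Boj14} decides it for regular functions under origin semantics, where each output letter must keep the input position that produced it. Under that semantics the first transducer of our example is not FO definable. Colcombet, Dou\'eneau-Tabot and Lopez \cite{CDL23} treat polyregular functions with outputs in $\mathbb Z$, and Lopez \cite{Lop25} treats commutative ones with outputs in $\mathbb N$. Steadiness is a word-valued analogue of the ultimately $1$-polynomial functions of \cite{CDL23}. The gap between aperiodic machines and preservation of aperiodic languages under preimage is studied in \cite{CCP20}.

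Several of our tools come from earlier work. Lemma~\ref{lem:delay} is a variant of the bounded delay theorem of Filiot, Jecker, L\"oding and Winter \cite{FJLW23}, who introduced the idea of comparing origins only at the ends of periodic blocks. Lemma~\ref{lem:pump} is a form of the pumping lemma for two-way transducers \cite{Roz86,BGMP18}. Cutting the output according to a factorisation of the input is the viewpoint of \cite{Boj14} and of the protocols of \cite{BLSY26}. Locating mismatches with counters goes back to Gurari \cite{Gur82}.

\medskip\noindent\textbf{Structure of the paper.}
Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:steady} and~\ref{sec:delay} develop tools on sequences of words and on origins. Theorems~\ref{thm:main}, \ref{thm:pspace} and~\ref{thm:width} are proved in Sections~\ref{sec:equiv}, \ref{sec:decide} and~\ref{sec:width} respectively.

\section{Preliminaries}\label{sec:prelim}

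\subsection{Words and languages}

We write $w[j]$ for the $j$th letter of $w$, and $(i,j]$ for $\{i+1,\dots,j\}$. A word has \emph{period} $d$ if $w[j]=w[j+d]$ whenever both positions exist. A nonempty word is \emph{primitive} if it is not a power of a shorter word; its cyclic shifts are then pairwise distinct and primitive. By the theorem of Fine and Wilf, a word of length at least $d+d'$ with periods $d$ and $d'$ has period $\gcd(d,d')$ \cite{Lot83}. The \emph{convolution} of finitely many words writes them on parallel tracks, aligned on the left and padded on the right.

We use the compactness theorem for word equations \cite{AL85}: every system of equations in finitely many unknowns, with constants from a finite alphabet $\Gamma$, has the same solutions in $\Gamma^*$ as one of its finite subsystems.

An \emph{iteration} is a sequence of the form $(uv^nw)_{n\geq0}$. A regular language is \emph{aperiodic} if its syntactic monoid is aperiodic, or equivalently if it is FO definable \cite{Sch65,MP71}.

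\begin{lemma}\label{lem:lang}
A regular language is aperiodic if and only if membership in it is eventually constant along every iteration.
\end{lemma}
\begin{proof}
Necessity is clear. Conversely, let $v^e$ be idempotent in the syntactic monoid, with $e\geq1$. For all $u,w$ and large $k$, the words $uv^{ke}w$ and $uv^{ke+1}w$ are both inside or both outside the language. The same then holds for $k=1$, so $v^e$ and $v^{e+1}$ are syntactically equivalent.
\end{proof}

In particular, a steady regular function has an aperiodic domain.

\subsection{Two-way transducers and logical transductions}

A 2DFT is a deterministic finite automaton whose head moves left or right on $\lend w\rend$ and whose transitions each output a word over $\Gamma$. It starts on $\lend$, and it stops and accepts on reaching $\rend$ in a final state. The \emph{behaviour} of a word records, for each side and state in which the head may enter it, the side and state in which the head leaves, if it does. Behaviours form the transition monoid, and the 2DFT is \emph{aperiodic} if this monoid is.

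An \emph{MSO transduction} $T$ with $c$ copies is given by formulas evaluated on $\lend w\rend$, whose positions are $0,\dots,|w|+1$. A sentence defines the domain. Formulas with one free variable select a set of \emph{nodes} $(t,i)$, where $t$ is a position and $1\leq i\leq c$, and label them with output letters. Formulas with two free variables order the nodes linearly, and the output is the resulting word. The \emph{origin} of the node $(t,i)$ is $t$, and its \emph{rank} is its position in the output. An \emph{FO transduction} uses only FO formulas. Nodes on endmarkers are only a convenience: they can be moved to the first letter, the empty input being treated separately.

MSO transductions and 2DFTs define the same functions, and these regular functions are closed under composition \cite{EH01}. Equivalence of 2DFTs is decidable \cite{Gur82}.

\subsection{SD-regular transducer expressions}

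A prefix code $L\subseteq\Sigma^+$ has \emph{synchronisation delay} $d$ if $uvw\in L^*$ and $v\in L^d$ imply $uv\in L^*$. The \SDRTE{}s of \cite{DGK21} are generated by
\[
 C::=\bot\mid v\mid L\,?\,C:C\mid C\odot C\mid C\cdot C\mid [L,C]^{k\star}\mid[L,C]_r^{k\star},
\]
where $v\in\Gamma^*$ and $L$ is aperiodic. In the last two cases $L$ must also be a prefix code with some synchronisation delay.

The first three constructs are the empty function, a constant function, and a choice according to membership in $L$. The Hadamard product $\odot$ concatenates two outputs on the same input. The Cauchy product concatenates the outputs on the two parts of the unique factorisation of the input into words of the two domains. On $u_1\cdots u_n$ with all $u_i\in L$, the $k$-chained star concatenates the outputs of $C$ on the \emph{windows} $u_i\cdots u_{i+k-1}$, for $i=1,\dots,n-k+1$. Its reverse takes the windows in the opposite order.

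\begin{theorem}[\cite{CD15,DGK21}]\label{thm:known}
FO transductions, aperiodic 2DFTs and \SDRTE{}s define the same functions. An equivalent \SDRTE{} can be computed from an aperiodic 2DFT.
\end{theorem}

\section{Steady sequences of words}\label{sec:steady}

A \emph{pattern} is an expression $\Pi(n)=x_0y_1^nx_1\cdots y_m^nx_m$, with $m\geq0$, in a variable $n\geq0$. Empty words $y_i$ can be discarded. For $a,b\in\mathbb N$, the map $n\mapsto\Pi(an+b)$ is again given by a pattern. A sequence $(w_n)$ is \emph{steady} if $w_{n_0+n}=\Pi(n)$ for some $n_0$, some pattern $\Pi$ and all $n\geq0$. So a function is steady if it maps each iteration to a sequence that is eventually undefined or steady.

\subsection{Runs on powers of a word}

Fix a 2DFT with $N$ states computing $f$, let $p=N!$, and let $v\neq\varepsilon$. Start the transducer in some state on the first letter of $vvv\cdots$, and stop it if it exits on the left. Let $q_i$ be the state in which it first enters the $i$th copy of $v$. The $i$th \emph{lap} lasts from that moment until it first enters copy $i+1$. Let $o_i$ be the output of this lap.

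If $q_i=q_j$ with $i<j$, then by determinism the $j$th lap exists and is a translate of the $i$th. Hence $o_i=o_j$ and $q_{i+1}=q_{j+1}$. There are therefore two cases.
\begin{itemize}
\item The run never enters copy $N+1$. It is then the same on all $v^n$ with $n\geq N$.
\item The run is a \emph{crossing}: it leaves each $v^n$ on the right in state $q_{n+1}$, with output $o_1\cdots o_n$. Moreover $q_{i+p}=q_i$ and $o_{i+p}=o_i$ for $i\geq N$.
\end{itemize}
Runs entering on the right are symmetric.

\begin{lemma}\label{lem:pump}
For all $u,w$, the value $f(uv^{N+kp}w)$ is defined for all $k\geq0$ or for none. In the first case it equals $\Pi_{u,v,w}(k)$, for a pattern in which each factor $y_i^k$ is the output of the last $kp$ laps of a crossing.
\end{lemma}
\begin{proof}
Cut the run whenever it passes one of the two borders of $v^{N+kp}$. The way each piece ends does not depend on $k$, so the same sequence of pieces occurs for all $k$. Only crossings have an output depending on $k$, namely $o_1\cdots o_N(o_{N+1}\cdots o_{N+p})^k$.
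\end{proof}

Given words $w_n$, call a sequence of positions $j_n$ of $w_n$ \emph{stable} if, for large $n$, the number $j_n$ is an affine function of $n$ and the letter $w_n[j_n]$ is constant. The order between two stable sequences is eventually constant.

\begin{lemma}\label{lem:fo}
Let $(w_n)$ be a steady sequence.
\begin{enumerate}
\item Its image under an FO transduction is eventually undefined or steady.
\item If an FO formula selects exactly one position $j_n$ of $w_n$ for all large $n$, then $(j_n)$ is stable.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take an aperiodic 2DFT for the transduction. In a crossing, the state $q_{n+1}$ is determined by the behaviour of $v^n$. It is thus eventually constant, and so is $o_n$. Cut the run on $x_0y_1^n\cdots y_m^nx_m$ at the borders of the factors $y_i^n$. For some $n_0$, the same sequence of pieces occurs for all $n\geq n_0$, and each piece outputs $xy^{n-n_0}$ for fixed words $x,y$. For (2), apply (1) to the transductions returning the prefix of length $j_n$ and the letter at $j_n$.
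\end{proof}

\subsection{Comparing patterns}

\begin{lemma}\label{lem:identity}
Two patterns that agree for infinitely many $n$ agree for all $n\geq0$.
\end{lemma}
\begin{proof}
Encode words injectively as integers in base $B=|\Gamma|+1$, using nonzero digits. Summing geometric series shows that the code of $\Pi(n)$ is a fixed rational linear combination of exponentials $B^{an}$ with $a\in\mathbb N$. A nontrivial such combination has a dominant term, and hence finitely many zeros.
\end{proof}

A pattern is \emph{primitive} if all its words $y_i$ are primitive. Every pattern can be made primitive by writing $(r^e)^n$ as $r^n\cdots r^n$. Two sequences are \emph{close} if the edit distance between their $n$th terms is bounded.

\begin{lemma}\label{lem:align}
If two primitive patterns $x_0y_1^n\cdots y_m^nx_m$ and $x'_0(y'_1)^n\cdots(y'_{m'})^nx'_{m'}$ are close, then $m=m'$ and $|y_i|=|y'_i|$ for all $i$.
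\end{lemma}
\begin{proof}
Apart from boundedly many letters, the first word splits into boundedly many factors, each of which occurs in the second word with a bounded displacement. Let $i\leq\min(m,m')$, and suppose that $|y_j|=|y'_j|$ for $j<i$. Then $y_i^n$ and $(y'_i)^n$ start at a bounded distance from each other, so they have arbitrarily long common factors as $n$ grows. The theorem of Fine and Wilf and primitivity give $|y_i|=|y'_i|$. Finally $m=m'$, because the lengths of the two words differ by a bounded amount.
\end{proof}

\begin{lemma}\label{lem:conv}
The convolution of finitely many pairwise close steady sequences is steady.
\end{lemma}
\begin{proof}
Describe the sequences by primitive patterns with a common threshold. By Lemma~\ref{lem:align}, the numbers $m$, $d_i=|y_i|$ and $a_i=d_1+\dots+d_i$ are the same on all tracks. Choose $b$ such that, on every track, the factor $y_i^n$ covers $(a_{i-1}n+b,a_in-b]$.

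For large $n$, the factor of the convolution on this interval has period $d_i$ and length $d_in-2b$. Its first $d_i$ letters do not depend on $n$, since each $y_i^n$ starts at a fixed offset from $a_{i-1}n$. It is therefore of the form $\hat y_i^{\,n-n_0}\hat x_i$. Each of the $m+1$ remaining factors has bounded length and lies, on every track, at a fixed offset from the corresponding $x_i$. These factors are eventually constant.
\end{proof}

\section{Origins in equivalent transductions}\label{sec:delay}

Let $\tau\geq1$. A position $j$ of a word $o$ is a \emph{$\tau$-defect} if $j=|o|$, or if $j+\tau\leq|o|$ and $o[j]\neq o[j+\tau]$. For an MSO transduction $T$ and a given input, let $W_T(s,j)$ be the number of nodes with origin at most $s$ and rank at most $j$. We prove the form of the bounded delay theorem of \cite{FJLW23} that we need.

\begin{lemma}\label{lem:delay}
Let $T$ and $T'$ be MSO transductions defining the same partial function $f$. There are $\tau,K\geq1$ such that, for every input $w$ in the domain, every input position $s$ and every $\tau$-defect $j$ of $f(w)$,
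\[
 |W_T(s,j)-W_{T'}(s,j)|\leq K.
\]
\end{lemma}
\begin{proof}
Let $c$ bound the numbers of copies. Consider the formulas of $T$ and $T'$, together with those saying that a node is last and that two nodes are consecutive. Each has at most two free variables. There is a morphism $\psi$ to a finite monoid $M$ such that their truth values depend only on the order of the chosen positions, the letters there, and the $\psi$-images of the factors before, between and after them. Put $\tau=(c|M|^2)!$.

Fix $w$ and a $\tau$-defect $j$. Let $\xi_i$ and $\xi'_i$ be the nodes of rank $j+i$ in $T$ and $T'$, for $0\leq i\leq\tau$. If $j=|f(w)|$, take only $i=0$. Mark the origins of these nodes and both endmarkers. There are at most $2\tau+4$ marked positions, and we call the factors between them \emph{gaps}.

Give each input position $t$ the weight
\[
 \#\{\text{$T$-nodes $\leq\xi_0$ with origin $t$}\}-\#\{\text{$T'$-nodes $\leq\xi'_0$ with origin $t$}\}.
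\]
Weights lie between $-c$ and $c$. Their total is the rank of $\xi_0$ minus the rank of $\xi'_0$, which is $0$. We have to bound their partial sums.

Fix a gap $g$. Each factorisation $g=g_1ag_2$ with $a$ a letter defines an edge
\[
 (\psi(g_1),\psi(ag_2))\xrightarrow{\ a\ }(\psi(g_1a),\psi(g_2)),
\]
and this edge determines the weight of the position. The gap traces a path from $(1,\psi(g))$ to $(\psi(g),1)$ through all these edges. Any path with the same ends in this graph is the path traced by its label $g'$, as one sees by computing first components forwards and second components backwards. In particular $\psi(g')=\psi(g)$. Replacing $g$ by $g'$ thus keeps the input in the domain and preserves all our formulas on marked positions. It also preserves the weights outside the gap and the weight of each edge.

Suppose that a simple cycle of the graph has weight $d\neq0$. Then $|d|\leq c|M|^2$, so $d$ divides $\tau$. Insert $\tau/|d|$ rounds of this cycle into the path. On the new input, the ranks of $\xi_0$ and $\xi'_0$ differ by exactly $\tau$. If $j=|f(w)|$, both nodes are still last, so $T$ and $T'$ have outputs of different lengths, which is impossible. Otherwise the $\xi_i$ are still consecutive, and so are the $\xi'_i$. Then $\xi_0$ and $\xi'_\tau$ have equal ranks, or $\xi_\tau$ and $\xi'_0$ do. This is also impossible, since their labels differ.

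All simple cycles therefore have weight $0$, so each prefix of a gap has weight at most $c|M|^2$ in absolute value. We can take $K=(2\tau+4)\,c\,(|M|^2+1)$.
\end{proof}

\section{The Equivalence of SDRTE and Steady Regular Functions}\label{sec:equiv}

Until Section~\ref{sec:proofmain}, we fix a \emph{total} steady regular function $f\colon\Sigma^*\to\Gamma^*$ and show that it is an FO transduction.

\subsection{Splitting the output at a cut}

For $m$-tuples of words, write $\bar x*\bar y=x_1y_1\cdots x_my_m$.

\begin{definition}
A \emph{splitting} of $f$ consists of an integer $m\geq1$, two finite partitions $\cU,\cV$ of $\Sigma^*$ into regular languages and, for all $U\in\cU$ and $V\in\cV$, two $m$-tuples $\alpha^{U,V}$ and $\beta^{U,V}$ of regular functions, with domains $U$ and $V$ respectively, such that
\[
 f(uv)=\alpha^{U,V}(u)*\beta^{U,V}(v)\qquad\text{for all }u\in U,\ v\in V.
\]
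The components of the $\alpha^{U,V}$ are the \emph{left functions}, and those of the $\beta^{U,V}$ are the \emph{right functions}.
\end{definition}

Any 2DFT for $f$ provides a splitting. Classify $u$ and $v$ by their behaviours. The classes determine the sequence of states in which the run passes the border between $\lend u$ and $v\rend$, and this sequence has bounded length. The left and right functions are the outputs of the successive pieces, padded with empty words.

These functions need not be steady. In the example of the introduction, one of them is $a^n\mapsto a^{\lceil n/2\rceil}$. We repair this by recovering the left functions from finitely many values $f(uv)$, in a first-order way.

\begin{lemma}\label{lem:oneside}
Every splitting of $f$ can be turned into one whose left functions are steady and whose right functions are among the original right functions.
\end{lemma}
\begin{proof}
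Fix $V\in\cV$. For $U,U_1\in\cU$, consider the system
\begin{equation}\label{eq:system}
 \bar x*\beta^{U,V}(v)=\bar x'*\beta^{U_1,V}(v)\qquad(v\in V)
\end{equation}
in the $2m$ unknowns $\bar x,\bar x'$. By compactness, there is a finite nonempty $V_0\subseteq V$ such that each of these finitely many systems is equivalent to its restriction to $V_0$. For $u\in\Sigma^*$, let $Z(u)$ be the convolution of the words $f(uv)$ with $v\in V_0$.

\emph{The function $Z$ is regular and steady.} For $u\in U$, a one-way transducer computes $Z(u)$ from $\alpha^{U,V}_1(u)\#\cdots\alpha^{U,V}_m(u)\#$. It copies ordinary letters to all tracks, replaces the $i$th $\#$ by the fixed word $\beta_i^{U,V}(v)$ on track $v$, and stores the bounded lag between tracks in its state. Hence $Z$ is regular. The same description bounds the edit distance between two tracks, independently of $u$. If $(u_n)$ is an iteration, then so is each $(u_nv)$. The tracks of $Z(u_n)$ are thus steady and pairwise close, and Lemma~\ref{lem:conv} applies.

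\emph{New left functions.} Let $U\in\cU$, and let $u$ be any word, not necessarily in $U$. Call $\bar x$ a \emph{$U$-solution} for $u$ if
\begin{equation}\label{eq:solution}
 f(uv)=\bar x*\beta^{U,V}(v)
\end{equation}
for all $v\in V_0$. Then \eqref{eq:solution} holds for all $v\in V$. To see this, apply the choice of $V_0$ to \eqref{eq:system}, with $U_1$ the class of $u$ and $\bar x'=\alpha^{U_1,V}(u)$.

A $U$-solution is determined by the numbers $j_i=|x_1\cdots x_i|$, which are positions of $\lend Z(u)\rend$. Let $b_i(v)=|\beta^{U,V}_1(v)\cdots\beta^{U,V}_i(v)|$. Positions $0=j_0\leq j_1\leq\dots\leq j_m$ come from a solution exactly when the following hold for all $v\in V_0$ and all $i$:
\begin{itemize}
\item track $v$ has length $j_m+b_m(v)$;
\item track $v$ carries $\beta_i^{U,V}(v)$ on the interval $(j_i+b_{i-1}(v),\,j_i+b_i(v)]$;
\item for $j\in(j_{i-1},j_i]$, the letter of track $v$ at position $j+b_{i-1}(v)$ does not depend on $v$.
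\end{itemize}
As $V_0$ is finite, these are FO conditions on $Z(u)$. So there are FO transductions $g_1,\dots,g_m$ that map $Z(u)$ to the components of the solution with lexicographically least $(j_1,\dots,j_m)$, and are undefined if there is no solution. The functions $g_i\circ Z$ are regular, and they are steady by Lemma~\ref{lem:fo}. Their common domain $S_{U,V}$ is therefore aperiodic, and it contains $U$.

\emph{The new splitting.} Let $\cU'$ be the partition generated by all the languages $S_{U,V}$. Its classes are aperiodic. For fixed $V$ the languages $S_{U,V}$ cover $\Sigma^*$, so each $U'\in\cU'$ is contained in one of them. On $U'\times V$, use the corresponding functions $g_i\circ Z$, restricted to $U'$, together with $\beta^{U,V}$. Restriction to an aperiodic language preserves steadiness.
\end{proof}

\begin{proposition}\label{prop:split}
The function $f$ has a splitting whose left and right functions are all steady. In particular, the classes of both its partitions are aperiodic.
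\end{proposition}
\begin{proof}
Reversing inputs and outputs preserves regularity and steadiness, and exchanges the two sides of a splitting. So Lemma~\ref{lem:oneside} also holds with left and right exchanged. Apply the lemma and then this mirror version. The second application introduces no new left functions.
\end{proof}

\subsection{Choosing the origins}

Fix a splitting as in Proposition~\ref{prop:split}. For an input $w$ and $0\leq t\leq|w|$, write $w=uv$ with $|u|=t$. The splitting cuts $f(w)$ into $2m$ factors. Let $L_t$ be the set of output positions in the factors that come from left functions. The sets $L_t$ and $L_{t+1}$ may be very different, and our next task is to bring them close together.

Let $T$ be an MSO transduction for $f$, with $c$ copies. Encode a pair $(w,t)$ by marking the first $t$ letters of $w$. The function $(w,t)\mapsto f(w)$ is defined by two MSO transductions. One is $T$, ignoring the marks. The other, $T'$, follows the splitting: it produces the values of left functions with origins at most $t$, and those of right functions with origins greater than $t$. Let $\tau$ and $K$ be given by Lemma~\ref{lem:delay} for this pair.

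Cut $f(w)$ after each $\tau$-defect, and call the resulting intervals \emph{blocks}. They do not depend on $t$, and each carries a word with period $\tau$.

We may assume that \emph{the origins of $T$ are nondecreasing within each block}. Indeed, blocks are MSO definable on the nodes of $T$. Reorder the nodes of each block by origin, breaking ties by copy number, and relabel the $k$th node with the $k$th letter of the block. This letter is determined by $k\bmod\tau$ and the first $\tau$ letters of the block, so we obtain an MSO transduction for $f$. The numbers $W_T(s,j)$ at defects $j$ are unchanged, so the conclusion of Lemma~\ref{lem:delay} still holds with the same $\tau$ and $K$.

Now let $D_t$ consist of the first $|L_t\cap B|$ positions of each block $B$. Set $D_{-1}=\emptyset$, and let $D_{|w|+1}$ be the set of all output positions. For $0\leq t\leq|w|+1$, define
\[
 \pi_i(w,t)=\text{the $i$th smallest element of }D_t\setminus D_{t-1},\text{ if there is one.}
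\]
Every output position is of this form. The pairs $(t,i)$ will be the nodes of our FO transduction.

\begin{lemma}\label{lem:names}
\begin{enumerate}
\item There is a constant $H$ with $|D_t\setminus D_{t-1}|\leq H$ for all $w$ and $t$.
\item For each $i$, the relation ``the $T$-node $\xi$ has rank $\pi_i(w,t)$'' between $\xi$ and $t$ is MSO definable.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $O_t$ be the set of ranks of $T$-nodes with origin at most $t$. It equals $D_t$ for $t=-1$ and for $t=|w|+1$. For the other values of $t$, put
\[
 \Delta_t(j)=|L_t\cap(0,j]|-|O_t\cap(0,j]|=W_{T'}(t,j)-W_T(t,j),
\]
where $T'$ is run on $(w,t)$. Then $|\Delta_t(j)|\leq K$ when $j$ is $0$ or a defect. In a block $B=(j',j]$, both $D_t$ and $O_t$ are initial segments, and
\begin{equation}\label{eq:block}
 |D_t\cap B|-|O_t\cap B|=\Delta_t(j)-\Delta_t(j').
\end{equation}

(1) The size of the symmetric difference of $D_t$ and $O_t$ is the sum, over all blocks, of the absolute value of \eqref{eq:block}. The function $\Delta_t$ is monotone along each of the $2m$ factors of the splitting. The contributions of the blocks inside one factor thus telescope to at most $2K$. There are at most $2m$ other blocks, each contributing at most $2K$. The symmetric difference therefore has size at most $8mK$. Since $|O_t\setminus O_{t-1}|\leq c$, we can take $H=c+16mK$.

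(2) Let $\eta$ be a $T$-node whose rank $j$ is a defect. For a $T'$-node $\eta'$ and an input position $s$, consider
\[
 \#\{\text{$T'$-nodes $\leq\eta'$ with origin $\leq s$}\}-\#\{\text{$T$-nodes $\leq\eta$ with origin $\leq s$}\}.
\]
We have $\Delta_t(j)=d$ if and only if, for some $\eta'$, this quantity stays between $-K$ and $K$, equals $d$ at $s=t$, and equals $0$ at $s=|w|+1$. Indeed, the last condition says that $\eta'$ has rank $j$, and the bound then holds by Lemma~\ref{lem:delay}. A bounded counter with MSO definable increments can be described in MSO. So $\Delta_t(j)=d$ is an MSO property of $\eta$ and $t$.

By \eqref{eq:block}, $D_t\cap B$ is obtained by lengthening or shortening $O_t\cap B$ by a definable amount of at most $2K$. Hence ``the rank of $\xi$ is in $D_t$'' is MSO definable, and (2) follows.
\end{proof}

The sets $D_t$ depend on $T$ only through the constant $\tau$. This is why they inherit steadiness from the splitting.

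\begin{lemma}\label{lem:stable}
Let $w_n=uv^nw$ be an iteration, and let $t_n$ be a position at a fixed place in $\lend u$ or in $w\rend$. For each $i$, the sequence $\pi_i(w_n,t_n)$ of positions of $f(w_n)$ is eventually undefined or stable.
\end{lemma}
\begin{proof}
Suppose first that $t_n=t$ lies in $\lend u$, and let $s\in\{t-1,t\}$ with $s\geq0$. At the cut $s$, the prefix is fixed. The suffixes form an iteration, so they eventually stay in one class of $\cV$. Colour the positions of $L_s$ in $f(w_n)$. The coloured words are eventually products of fixed coloured words and steady uncoloured sequences. They thus form a steady sequence with a constant number $\lambda$ of coloured letters.

On words with $\lambda$ coloured letters, the $k$th element of $D_s$ is FO definable for each $k\leq\lambda$, since blocks are FO definable and we only need to count up to $\lambda$. By Lemma~\ref{lem:fo}, $D_s$ eventually consists of $\lambda$ stable sequences. The order and equalities between the elements of $D_t$ and $D_{t-1}$ are then eventually constant, which proves the claim.

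If $t_n$ lies in $w\rend$, the suffix is fixed at each cut $s\in\{t_n-1,t_n\}$ with $s\leq|w_n|$, and the prefixes form an iteration. Colour the complement of $L_s$ instead. The complement $\overline{D_s}$ consists of the last $|B\setminus L_s|$ positions of each block $B$. By the same argument, it eventually consists of a constant number of stable sequences. We conclude using $D_{t_n}\setminus D_{t_n-1}=\overline{D_{t_n-1}}\setminus\overline{D_{t_n}}$.
\end{proof}

\begin{proposition}\label{prop:total}
The function $f$ is an FO transduction.
\end{proposition}
\begin{proof}
For $i,i'\leq H$ and $a\in\Gamma$, consider the following properties of positions $t,t'$:
\begin{itemize}
\item $\pi_i(w,t)$ is defined and carries the letter $a$;
\item $\pi_i(w,t)$ and $\pi_{i'}(w,t')$ are defined, and $\pi_i(w,t)\leq\pi_{i'}(w,t')$.
\end{itemize}
By Lemma~\ref{lem:names}, each defines a regular language of words $\lend w\rend$ with marked positions. Consider an iteration over this extended alphabet. If the repeated factor contains a mark or an endmarker, the words are eventually not valid encodings. Otherwise validity is eventually constant, and for valid encodings membership is eventually constant by Lemma~\ref{lem:stable}. By Lemma~\ref{lem:lang}, both properties are FO definable.

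We now define an FO transduction with $H$ copies. A pair $(t,i)$ is a node if $\pi_i(w,t)$ is defined and no lexicographically smaller pair has the same value. Nodes are ordered by their values and labelled with the letters at those positions. They are in order-preserving bijection with the positions of $f(w)$, so the output is $f(w)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

\begin{proof}
Conditions (1) and (2) are equivalent by Theorem~\ref{thm:known}, and (2) implies (3) by Lemma~\ref{lem:fo}. Let $f$ be a steady regular function, possibly partial. Extend it by returning a fresh letter outside its domain. The extension is total, regular and steady, so it is an FO transduction by Proposition~\ref{prop:total}. The domain of $f$ is FO definable by Lemma~\ref{lem:lang}, and restricting to it gives (2).
\end{proof}

\section{Deciding steadiness}\label{sec:decide}

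Lemma~\ref{lem:pump} describes the effect of inserting $p$ copies of $v$. Steadiness asks that inserting one copy has a $p$th of this effect. We first make this precise, and then turn it into a test on letters.

\subsection{Roots of patterns}

Fix $p\geq1$ and a pattern $\Pi(k)=x_0y_1^kx_1\cdots y_m^kx_m$ with nonempty $y_i$. Write $y_i=r_i^{e_i}$ with $r_i$ primitive, and put $E_i=e_1+\dots+e_i$ and $a_i=|y_1\cdots y_i|$.

An index $0<i<m$ is \emph{flat} if $y_ix_iy_{i+1}$ has both periods $|y_i|$ and $|y_{i+1}|$. All other indices, including $0$ and $m$, are \emph{sharp}. If $i$ is flat, the theorem of Fine and Wilf shows that this word has period $|r_i|=|r_{i+1}|$, so that $r_ix_i=x_ir_{i+1}$. The bi-infinite word $\cdots r_ir_i\,x_i\,r_{i+1}r_{i+1}\cdots$ is then periodic. Conversely, if this bi-infinite word is periodic, every period of one of its tails is a period of the whole, so $i$ is flat.

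For consecutive sharp indices $h<i$ and arbitrary exponents, we thus have
\begin{equation}\label{eq:merge}
 r_{h+1}^{n_{h+1}}x_{h+1}\cdots x_{i-1}r_i^{n_i}=r_{h+1}^{\,n_{h+1}+\dots+n_i}\,x_{h+1}\cdots x_{i-1},
\end{equation}
and this word is a prefix of $r_{h+1}^\omega$. Call $\Pi$ \emph{divisible} if $p$ divides $E_i$ for every sharp $i$. Its \emph{root} is then the pattern
\[
 \Theta(n)=x_0z_1^nx_1\cdots z_m^nx_m,\qquad z_i=r_i^{\lfloor E_i/p\rfloor-\lfloor E_{i-1}/p\rfloor}.
\]
By \eqref{eq:merge}, we have $\Theta(kp)=\Pi(k)$ for all $k\geq0$.

\begin{lemma}\label{lem:divisible}
If $(w_n)$ is steady and $w_{kp}=\Pi(k)$ for all $k$, then $\Pi$ is divisible.
\end{lemma}
\begin{proof}
There are $k_0$ and a primitive pattern $\Theta'$ with $w_{k_0p+n}=\Theta'(n)$. Hence $\Pi(k_0+k)=\Theta'(kp)$. Write both sides as primitive patterns in $k$. On the left, replace $y_i^{k_0+k}$ by $e_i$ copies of $r_i^k$ followed by $y_i^{k_0}$. A sharp index $i$ of $\Pi$ becomes the sharp index $E_i$. On the right, replace each $r^{kp}$ by $p$ copies of $r^k$. Every index not divisible by $p$ is then flat.

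By Lemma~\ref{lem:align}, the two primitive patterns have the same number of repeated words, with the same lengths. Let $a$ be the total length of the first $l$ of them. Up to a shift, the bi-infinite word at an inner index $l$ is the limit, as $k$ grows, of the common value of the patterns seen from position $ak$. So the two patterns have the same sharp indices, and $p$ divides $E_i$ for sharp $i$.
\end{proof}

\subsection{A test on letters}

Let $P=\Pi(2)$ and $\sigma_i=\lfloor a_i/p\rfloor$. For $0\leq i\leq m$, let $J_i$ be the interval occupied in $P$ by $y_i^2x_iy_{i+1}^2$, where $y_0=y_{m+1}=\varepsilon$. A word $P'$ \emph{passes the test for $\Pi$} if the following hold.
\begin{description}
\item[(T1)] $p\,(|P'|-|P|)=a_m$.
\item[(T2)] For every sharp $i$, $p$ divides $a_i$, and $P'[j+\sigma_i]=P[j]$ for all $j\in J_i$.
\item[(T3)] For $0<i<m$ and $j,j'\in J_i$ with $j'-j=|y_i|$, if $P[j]=P[j']$ then $P'[j+\sigma_i]=P'[j'+\sigma_i]$.
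\end{description}
Under (T1), all these positions of $P'$ exist. No condition has flatness as a hypothesis. This matters because sharpness is witnessed by two letters, whereas flatness is not.

\begin{lemma}\label{lem:test}
$P'$ passes the test if and only if $\Pi$ is divisible and its root satisfies $P'=\Theta(2p+1)$.
\end{lemma}
\begin{proof}
For consecutive sharp indices $h<i$, let $(b,b']$ be the interval occupied in $P$ by
\[
 R=y_{h+1}^2x_{h+1}\cdots x_{i-1}y_i^2.
\]
Put $r=r_{h+1}$ and $d=|r|$. Then $R$ is a prefix of $r^\omega$, the number $d$ divides $|y_l|$ for $h<l\leq i$, and $a_i-a_h=d(E_i-E_h)$. The word $P$ alternates such factors $R$ with the words $x_i$ of sharp index. If $\Pi$ is divisible, then by \eqref{eq:merge} the word $\Theta(2p+1)$ is obtained from $P$ by replacing each $R$ with $r^{(E_i-E_h)/p}R$.

Suppose that $\Pi$ is divisible and $P'=\Theta(2p+1)$. The replacement of $R$ occupies $(b+\sigma_h,b'+\sigma_i]$, has period $d$, and has $R$ both as a prefix and as a suffix. This gives (T1) and (T2), and hence (T3) at sharp indices. For $h<l<i$, the interval $J_l+\sigma_l$ lies inside this replacement, because $\sigma_h\leq\sigma_l\leq\sigma_i$. This gives (T3) at $l$.

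Conversely, suppose that $P'$ passes the test, and let $R'$ be its factor on $(b+\sigma_h,b'+\sigma_i]$. Let $Y_l$ be the interval of $y_l^2$ in $P$. Consider in $P'$ the intervals
\[
 I_h=Y_{h+1}+\sigma_h,\qquad I_l=J_l+\sigma_l\quad(h<l<i),\qquad I_i=Y_i+\sigma_i.
\]
By (T2), $I_h$ carries $y_{h+1}^2$ and $I_i$ carries $y_i^2$. Together with (T3) and flatness, this shows that the factor on $I_l$ has period $|y_l|$ for all $h<l\leq i$. Moreover $I_{l-1}$ ends with $Y_l+\sigma_{l-1}$, while $I_l$ begins with $Y_l+\sigma_l$, and $0\leq\sigma_l-\sigma_{l-1}\leq|y_l|$. So the first $|y_l|$ positions of $I_l$ lie in $I_{l-1}$. As $d$ divides $|y_l|$, the period $d$ propagates from $I_h$ to the whole of $R'$.

Thus $R$ and $R'$ are prefixes of $r^\omega$ that both end with $r_i$, a word of length $d$. Since $r$ is primitive, $d$ divides $|R'|-|R|=d(E_i-E_h)/p$. Hence $p$ divides $E_i-E_h$, and $R'=r^{(E_i-E_h)/p}R$. By (T1) and (T2), the rest of $P'$ consists of the words $x_i$ of sharp index. So $\Pi$ is divisible and $P'=\Theta(2p+1)$.
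\end{proof}

\begin{proposition}\label{prop:criterion}
Let $f$ be computed by a 2DFT with $N$ states, and let $p=N!$. Then $f$ is steady if and only if the following holds for all $u,w$ and all $v\neq\varepsilon$: the values $f(uv^{N+2p}w)$ and $f(uv^{N+2p+1}w)$ are both undefined, or both are defined and the second passes the test for $\Pi_{u,v,w}$.
\end{proposition}
\begin{proof}
Fix $u,v,w$ and put $F_n=f(uv^{N+n}w)$. Apply Lemma~\ref{lem:pump} to the triples $(uv^n,v,w)$. It shows that whether $F_n$ is defined depends only on $n\bmod p$, and that $k\mapsto F_{n+kp}$ is given by a pattern when it is defined.

Suppose that $f$ is steady. Then all $F_n$ are defined or none is. In the first case, $\Pi_{u,v,w}$ has a root $\Theta$ by Lemma~\ref{lem:divisible}. We have $F_n=\Theta(n)$ for multiples $n$ of $p$, and hence for all large $n$, by steadiness and Lemma~\ref{lem:identity}. The patterns $k\mapsto F_{1+kp}$ and $k\mapsto\Theta(1+kp)$ thus agree for large $k$, and so also for $k=2$. By Lemma~\ref{lem:test}, $F_{2p+1}$ passes the test.

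Conversely, apply the condition to all triples $(uv^n,v,w)$. Again all $F_n$ are defined or none is. In the first case, Lemma~\ref{lem:test} gives patterns $\Theta_n$ with
\[
 \Theta_n(kp)=F_{n+kp}\quad(k\geq0),\qquad\Theta_n(2p+1)=F_{n+2p+1}.
\]
The equality $\Theta_{n+kp}(l)=\Theta_n(kp+l)$ holds for multiples $l$ of $p$, and hence for all $l$ by Lemma~\ref{lem:identity}. Therefore, for all $k$,
\[
 \Theta_{n+1}((k+2)p)=F_{n+kp+2p+1}=\Theta_{n+kp}(2p+1)=\Theta_n((k+2)p+1).
\]
Using Lemma~\ref{lem:identity} once more, we get $\Theta_{n+1}(l)=\Theta_n(l+1)$ for all $l$. So $F_n=\Theta_n(0)=\Theta_0(n)$ for all $n$, and the sequence is steady.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pspace}}

A \emph{counter automaton} is here a nondeterministic one-way automaton, with $\varepsilon$-moves, whose transitions add $-1$, $0$ or $1$ to each of its integer counters. The counters start at $0$ and are tested only at the end, where they must all be $0$. For a fixed number of counters, nonemptiness is decidable in nondeterministic logarithmic space. This is a special case of the result of Gurari and Ibarra on reversal-bounded counter machines \cite{GI81}.

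\begin{proof}
\emph{Lower bound.} Deciding whether a deterministic automaton accepts an aperiodic language is \PSPACE-hard \cite{CH91}. View the automaton as a 2DFT with empty outputs. Its function is an FO transduction exactly when its domain is aperiodic.

\emph{Upper bound.} Given a 2DFT $\A$ with $N$ states, we describe a counter automaton that accepts $u\#v\#w$ exactly when this triple violates the condition of Proposition~\ref{prop:criterion}. Note that $p=N!$ has polynomially many bits.

Cut the runs of $\A$ on $uv^{N+2p}w$ and $uv^{N+2p+1}w$ into \emph{passages}, that is, maximal pieces that stay within $\lend u$, within one copy of $v$, or within $w\rend$. The \emph{type} of a passage says which of these three words it reads, and on which side and in which state it starts. There are at most $6N$ types, and the type determines the passage up to translation.

The automaton first guesses a table. For each type, the table gives the outcome (an exit side and state, acceptance, or failure) and, unless the passage fails, whether its output is empty. The table is verified while the input is read, by maintaining the same information for the current prefix, as in Shepherdson's construction \cite{She59}.

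From the table alone, both runs can be followed passage by passage in polynomial space, since it suffices to store a type and the number of a copy of $v$. In particular, the table tells us which runs accept. If exactly one does, the triple is a violation, and if neither does, it is not.

Suppose that both accept, with outputs $P$ and $P'$. The runs have at most exponentially many passages. Laps begin and end at borders of copies of $v$. So the factors $x_i$ and $y_i$ of $P=\Pi_{u,v,w}(2)$, with the empty $y_i$ discarded, are the outputs of ranges of consecutive passages. These ranges can be computed from the table in polynomial space.

A failure of the test is witnessed by an index $i$ and at most four output positions, together with their letters.
\begin{itemize}
\item A failure of (T1) needs no position.
\item A failure of (T2) needs two positions of $y_ix_iy_{i+1}$ showing that $i$ is sharp, unless $i\in\{0,m\}$. It also needs either $p\nmid a_i$, or a position of $P$ and a position of $P'$ with different letters.
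\item A failure of (T3) needs two positions of $P$ and two of $P'$.
\end{itemize}
Apart from the condition $p\nmid a_i$, the numerical requirements are a fixed number of linear equations and inequalities. They involve these positions, the ends of $J_i$, and the numbers $|P|$, $|P'|$, $|y_i|$, $|y_{i+1}|$, $a_i$ and $a_m$. In particular, $j'=j+\sigma_i$ is written $0\leq a_i-p(j'-j)<p$.

The automaton guesses such a witness. It names an output position by the number of a passage, an occurrence of a transition in that passage, and an offset in the output of this transition. While reading the input, it guesses and checks the crossing sequences of one passage of each type that occurs, that is, the ordered lists of transitions used at each position. These lists have length at most $N$, since the passages terminate. It marks the chosen occurrences, which gives their letters, and records which transitions of the same passage precede them.

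Let $\ell_\kappa$ be the output length of a passage of type $\kappa$. Each number listed above has the form $\sum_\kappa n_\kappa\ell_\kappa$, up to an additive constant, where $n_\kappa$ counts the passages of type $\kappa$ in known ranges. For a named position we add the offset and the output length of the preceding transitions of its passage. Thus each linear form to be tested is a sum of one contribution per input position, plus a constant. Each contribution has polynomially many bits and is computable in polynomial space from the stored data.

We use one counter per constraint and add the contributions one unit at a time. Inequalities become equations by allowing extra decrements at the end. The residue $a_i\bmod p$ is kept in the state.

The resulting automaton has a fixed number of counters. Its states have polynomial length, and its transitions can be checked in polynomial space. Running the logarithmic-space nonemptiness algorithm on it, without constructing it, takes nondeterministic polynomial space. By Savitch's theorem, steadiness is in \PSPACE, and Theorem~\ref{thm:main} gives the upper bound.

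\emph{Computing an expression.} If the answer is positive, enumerate aperiodic 2DFTs until one is equivalent to $\A$, and apply Theorem~\ref{thm:known}.
\end{proof}

\section{No bounded width suffices}\label{sec:width}

Let $L=(a+b)^*c$, a prefix code with synchronisation delay $1$. Following \cite[Section~4.7]{DGK21}, define $f_k$ on $L^*$ by
\[
 f_k(u_1\cdots u_n)=u_{k+1}u_1\;u_{k+2}u_2\;\cdots\;u_nu_{n-k}\qquad(u_i\in L).
\]
It equals $[L,g]^{(k+1)\star}$, where $g(u_1\cdots u_{k+1})=u_{k+1}u_1$ has an \SDRTE{} of width $1$. We show that width $k$ is not enough.

We give origins to the output of an \SDRTE{} $C$ as follows. When a constant is evaluated on the factor occupying $(s,s']$, its letters receive the origin $s$. So any subexpression evaluated on $(s,s']$ produces origins between $s$ and $s'$. By induction on $C$, these are the origins of an MSO transduction $T_C$. Indeed, the factorisations and windows used by the combinators are unique and MSO definable. The number of letters with a given origin stays bounded, since a product adds two such bounds and a $k$-chained star multiplies one by at most $k+1$.

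Fix a word $z$ of length $\ell\geq1$. An interval of the output is \emph{forward} if the origin never drops by more than $k\ell$ from one of its letters to any later one. It is \emph{backward} if the origin never rises by more than $k\ell$ in this way.

\begin{lemma}\label{lem:sweeps}
For every \SDRTE{} $C$ of width at most $k$, there is a number $B$ such that the output of $C$ on any factor of $z^\omega$ in its domain splits into at most $B$ intervals, each forward or backward.
\end{lemma}
\begin{proof}
We use induction on $C$. The claim is clear for $\bot$ and for constants, and it passes to choices and to both products.

Consider a chained star over a prefix code $S$ with synchronisation delay $d$. Let $v_1\cdots v_n$ be a factor of $z^\omega$, with all $v_i\in S$. Each suffix of $z^\omega$ has at most one prefix in $S$, and there are at most $\ell$ distinct suffixes. So the $v_i$ range over a finite set. The first $d$ windows thus produce boundedly many letters, which we treat as intervals of length one.

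We claim that $|v_i|\leq\ell$ for $i>d$. Otherwise the word $v_{i-d}\cdots v_{i-1}\in S^d$ occurs again $\ell$ positions to the right, ending strictly inside $v_i$. By synchronisation, $v_1\cdots v_{i-1}v'\in S^*$ for a nonempty proper prefix $v'$ of $v_i$. This is impossible for a prefix code.

All remaining windows therefore have length at most $k\ell$. Together they produce one forward interval, or one backward interval in the case of a reverse star.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Suppose that $C$ has width at most $k$ and defines $f_k$. Let $T$ be the MSO transduction for $f_k$ in which each output letter originates at the input letter it copies. Take $\tau$ and $K$ from Lemma~\ref{lem:delay} for $T$ and $T_C$. Choose $\ell>\max(\tau,4K+1)$ and $z=a^{\ell-1}c$, and take $B$ from Lemma~\ref{lem:sweeps}.

On the input $z^n=u_1\cdots u_n$ with $n>k$, the output is $z^{2(n-k)}$, and each of its letters $c$ is a $\tau$-defect. Consider an output copy of $u_i$, and apply Lemma~\ref{lem:delay} at its two ends. For every $s$, the numbers of its letters with origin at most $s$ in $T$ and in $T_C$ differ by at most $2K$. In $T$, its origins are exactly the positions of $((i-1)\ell,i\ell]$. Hence in $T_C$ it has a letter with origin at most $(i-1)\ell+2K+1$, and a letter with origin at least $i\ell-2K$.

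Within three consecutive output copies $u_{i+k}\,u_i\,u_{i+k+1}$, the origin in $T_C$ therefore both drops and rises by at least
\[
 (k+1)\ell-4K-1>k\ell.
\]
Every output interval of length $5\ell$ contains three such copies, so it is neither forward nor backward. Lemma~\ref{lem:sweeps} now gives $2(n-k)\ell\leq5\ell B$ for all $n>k$, a contradiction.
\end{proof}

\section{Conclusion}

As for languages, iterating a single factor detects every obstruction to first-order definability of a regular function, and the resulting decision problem is \PSPACE-complete.

Some questions remain. Our space bound concerns the decision only, and we have not estimated the size of the smallest equivalent \SDRTE{} or aperiodic 2DFT. In view of Theorem~\ref{thm:width}, one may also ask whether the least width needed for a given function is computable. Finally, our proof uses the linear growth of regular functions, through splittings with boundedly many factors. We do not know a counterpart of Theorem~\ref{thm:main} for polyregular functions or for infinite words.

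\end{document}
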